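\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\id}{\operatorname{id}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\bE}{\mathbf E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title{Reversible parabolic diffeomorphisms of $(\C^2,0)$\\ with an isolated fixed point\\ and non-flat exceptional CR-singularities}
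\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify analytically, within each formal class, the reversible parabolic germs of $(\C^2,0)$ whose tangent-to-identity iterate has an isolated fixed point and a formal first integral with an isolated critical point. No analytic first integral is required. The modulus is a cocycle of transition maps between canonical families of invariant annuli.

For every finite exceptional Bishop invariant, it follows that an open and dense set of real analytic surfaces in $\C^2$, none of them holomorphically flat, is classified by the formal class together with finitely many holomorphic maps.

Some hypothesis is necessary: in the flat case left open by Klime\v s and Stolovitch, we prove that there is no complete Borel invariant.
\end{abstract}

\section{Introduction}

By the work of Birkhoff \cite{Bi}, \'Ecalle \cite{Ec} and Voronin \cite{Vo}, a parabolic germ of $(\C,0)$ is determined analytically by its formal class and by the transition maps between its sectorial normalizations. One reason to look for such a theorem in dimension two comes from real analytic surfaces with a hyperbolic CR-singularity,
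\[
M:\ z_2=\gamma^{-1}z_1\bar z_1+z_1^2+\bar z_1^2+O(|z_1|^3),\qquad \gamma\in\,]\tfrac12,\infty].
\]
Moser and Webster \cite{MW} showed that their formal, resp.\ analytic, equivalence classes are in bijection with the conjugacy classes of triples $(\tau_1,\tau_2,\rho)$. Here $\tau_1,\tau_2$ are holomorphic reflections of $(\C^2,0)$, and $\rho$ is an antiholomorphic involution with $\tau_2=\rho\tau_1\rho$. The multipliers $\lambda^{\pm1}$ of the reversible map $\phi=\tau_1\tau_2$ satisfy $\lambda+\lambda^{-1}=\gamma^{-2}-2$. The surface is \emph{exceptional} if $\lambda$ is a root of unity. Its order $p$ equals $2$ for $\gamma=\infty$ and is at least $3$ otherwise.

Klime\v s and Stolovitch \cite{KS} studied the exceptional case when $\phi$ has an analytic first integral of Morse type, that is, when $M$ is \emph{holomorphically flat}. They found the formal normal forms, and they obtained the analytic classification for all formal types but one, their type (a). Flat surfaces are nowhere dense, and to our knowledge no classification of non-flat exceptional surfaces is known; see the survey \cite{GS}. In this article we classify the generic non-flat surfaces with $\gamma<\infty$, and we show that type (a) has no complete numerical invariants.

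The normalizations of \cite{KS} are built on the level curves of the first integral, and are made unique by their behavior at a curve of fixed points. Neither is available for a generic surface. We use instead closed trajectories, in non-real time, of the formal infinitesimal generator. Reversibility forces them to persist as invariant annuli of the map, and these annuli provide canonical coordinates.

Invariant curves with complex rotation number go back to Arnold; see \cite{BG,CMS}. We construct ours with a counterterm in the manner of R\"ussmann \cite{Ru} and a summation formula of N\"orlund type \cite{No}. \'Ecalle \cite{Ec} attached other invariants to tangent-to-identity germs in several variables. Their completeness is asserted under irrationality and Diophantine conditions on the directors (see \cite{Ab}), whereas a formal first integral makes the directors rational. The recent classification in \cite{CS} concerns one-resonant Diophantine multipliers, and does not apply here either.

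\subsection{Notations}

We write $\xi=(x,y)$ and $\sigma(x,y)=(x,-y)$, and we call the line $\{y=0\}$ the \emph{mirror}. In the coordinates $\xi_1=x+y$, $\xi_2=x-y$, the reflection $\sigma$ exchanges $\xi_1$ and $\xi_2$. We put
\[
h=\xi_1\xi_2,\qquad \bE=\xi_1\partial_{\xi_1}-\xi_2\partial_{\xi_2},\qquad X_H=H_y\partial_x-H_x\partial_y .
\]
The derivative of $f$ along a vector field $X$ is $X.f$, and $\exp(tX)$ is the flow of $X$ in complex time.

\subsection{Classification of reversible parabolic diffeomorphisms}

\begin{assumptions}\label{ass}
The pair $(\phi,\tau)$ of holomorphic germs of $(\C^2,0)$ satisfies:
\begin{enumerate}
\item $\tau$ is a reflection, $\tau\phi\tau=\phi^{-1}$, and $F=\phi^{p}$ is tangent to the identity for some $p\ge1$;
\item the origin is an isolated fixed point of $F$;
\item $F$ has a \emph{formal} first integral with finite Milnor number $\mu$.
\end{enumerate}
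\end{assumptions}

The third condition follows from the first two if $\phi$ preserves area, since the formal generator of $F$ is then Hamiltonian. Below, $N_0<N$ are two integers depending only on $\mu$. They are chosen in Section~\ref{sec:class}.

\begin{definition}[Model]
A \emph{model} is a vector field $X=U X_H$, where $U,H$ are polynomials even in $y$, $U(0)\neq0$, $H=O(|\xi|^3)$, and $H$ has Milnor number $\mu$. Its \emph{model class} consists of the germs $F=\exp X+O(|\xi|^N)$ reversed by $\sigma$.
\end{definition}

Under Assumptions~\ref{ass}, in coordinates where $\tau=\sigma$, the germ $F$ lies in a model class (Lemma~\ref{lem:model}).

\begin{definition}[Admissible loops]\label{def:loop}
Let $x\ne0$ be small, and put $\epsilon=|x|$ and $\eta=\frac1{4\mu}$. An \emph{admissible loop at $x$} is a curve $\Gamma=\{\chi(s)+is: s\in\R\}$, with $\chi$ real, odd and of Lipschitz constant $<2$, together with a period $\omega_0\in\Gamma$, such that:
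\begin{enumerate}
\item $\Gamma+\omega_0=\Gamma$, and $\ell=\IM\omega_0$ satisfies $1<\ell<\epsilon^{-\mu^2}$;
\item the solution $t\mapsto\exp(tX)(x,0)$ continues analytically along $\Gamma$, stays in $\{|\xi|<\epsilon^\eta\}$, and returns to $(x,0)$ at $t=\omega_0$.
\end{enumerate}
An \emph{atlas} is a covering of a punctured disc in the mirror by at most countably many discs or sectors $D_i$, with an admissible loop at each $x\in D_i$ depending continuously on $x$.
\end{definition}

\begin{theorem}[Sectorial normalization]\label{thm:sect}
Every model has an atlas. Fix one, and let $F$ be in the model class. For small $z\in D_i$ there are a number $\omega_i(z)\notin\R$ and a holomorphic curve $T\mapsto\Psi_i(z,T)$, defined on an $\omega_i(z)$-periodic strip containing the unit disc, such that
\begin{equation}\label{eq:Psi}
\begin{aligned}
\Psi_i(z,T+1)&=F(\Psi_i(z,T)),&\qquad \Psi_i(z,-T)&=\sigma\Psi_i(z,T),\\
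\Psi_i(z,T+\omega_i(z))&=\Psi_i(z,T),& \Psi_i(z,0)&=(z,0).
\end{aligned}
\end{equation}
This is the only solution of \eqref{eq:Psi} close to the admissible loop, in the sense of Lemma~\ref{lem:curve}. It is holomorphic in $z$, and $\Psi_i$ is a local biholomorphism along $T=0$.
\end{theorem}

The transition maps $\psi_{ij}=\Psi_i^{-1}\circ\Psi_j$ are defined near $(D_i\cap D_j)\times\{0\}$. By \eqref{eq:Psi} they have the form
\[
\psi_{ij}(z,T)=\Big(z+\sum_{k\ge1}a_{ij}^{k}(z)(\cos2\pi kT-1),\ \ T+\sum_{k\ge1}b_{ij}^{k}(z)\sin2\pi kT\Big).
\]
We call $\{\omega_i,\psi_{ij}\}$ the \emph{modulus} of $F$. The moduli of $F$ and $\tilde F$ \emph{agree} if there is a holomorphic germ $g(z)=z+O(z^{N_0})$ such that, for all $i,j$ and all small $z$,
\begin{equation}\label{eq:agree}
\tilde\omega_i\circ g=\omega_i,\qquad \tilde\psi_{ij}\circ(g\times\id)=(g\times\id)\circ\psi_{ij}.
\end{equation}
The left sides make sense because the charts at $z$ extend to a disc containing $g(z)$ (Proposition~\ref{prop:annuli}).

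\begin{theorem}[Analytic classification]\label{thm:main}
Let $F,\tilde F$ be in the same model class, and suppose that they are conjugated by a formal map $\hat G=\id+O(|\xi|^N)$ commuting with $\sigma$. Then $\hat G$ is the only such formal conjugacy, and the following are equivalent:
\begin{enumerate}
\item $\hat G$ converges;
\item $(F,\sigma)$ and $(\tilde F,\sigma)$ are conjugated by an analytic map $\id+O(|\xi|^N)$;
\item the moduli of $F$ and $\tilde F$ agree.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:general}
Any formal conjugacy between two pairs satisfying Assumptions~\ref{ass} can be put in this form: linearize both reflections, and change the coordinates of the second pair by a Taylor polynomial of the conjugacy. Thus two pairs $(\phi,\tau)$, or two Moser--Webster triples, are analytically conjugated if and only if one of their formal conjugacies passes the test (3).
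\end{remark}

\subsection{Non-flat exceptional CR-singularities}

Let $M$ be exceptional with $p\ge3$. Put $u=\xi_1^p+\xi_2^p$ and $\Lambda=\diag(\lambda,\lambda^{-1})$. In formal Poincar\'e--Dulac coordinates, $\tau_1=\sigma$ and $\phi=\Lambda\exp(\frac1p\hat X)$, where (see Section~\ref{sec:CR})
\begin{equation}\label{eq:PD}
\hat X=P(h,u)\big(\xi_1^{p-1}\partial_{\xi_2}-\xi_2^{p-1}\partial_{\xi_1}\big)+Q(h,u)\,\bE,\qquad Q(0)=0 .
\end{equation}
Let $a=P(0)$ and $b=\partial_hQ(0)$. We call $M$ \emph{generic} if $a\ne0$ and if, in addition, $b^2\neq a^2$ when $p=4$, and $b\ne0$ when $p\ge5$.

\begin{theorem}[Classification of non-flat surfaces]\label{thm:CR}
Let $\gamma<\infty$ be exceptional.
\begin{enumerate}
\item The generic surfaces form an open dense set, defined by conditions on a finite jet. No surface with $a\neq0$ is holomorphically flat.
\item If $a\ne0$ and the fixed point of $\phi^p$ is isolated, then $(\phi,\tau_1)$ satisfies Assumptions~\ref{ass}. Hence a formal equivalence between two such surfaces converges if and only if their moduli agree. The fixed point is isolated if $M$ is generic, and also if $a\neq0$ and $p$ is odd.
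\item For a generic surface there is an atlas of finitely many sectors, on which the $\omega_i$ are injective. Two moduli then agree if and only if the finitely many maps
\[
\varphi_{ij}=(\omega_i\times\id)\circ\psi_{ij}\circ(\omega_j\times\id)^{-1}
\]
coincide near $\omega=\infty$.
\end{enumerate}
\end{theorem}

\subsection{The formal type (a)}

One would like complete invariants for all exceptional surfaces. If these are to be numbers, such as the Taylor coefficients of countably many functions, this is impossible already for flat surfaces. Let $R(\vartheta)=\diag(e^{i\vartheta},e^{-i\vartheta})$ in the coordinates $(\xi_1,\xi_2)$, and consider the triple
\begin{equation}\label{eq:typea}
\tau_1=R(\alpha(h))\,\sigma,\qquad \tau_2=\sigma R(\alpha(h)),\qquad \rho(\xi)=\bar\xi,
\end{equation}
where $\alpha(h)=\alpha_0\pm h^s$, $e^{2i\alpha_0}=\lambda$ and $s\ge1$. For exceptional $\lambda$ this is the normal form of type (a) in \cite{KS}.

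\begin{theorem}[Non-classifiability]\label{thm:wild}
Let $\gamma\in\,]\frac12,\infty]$, exceptional or not, and let $s\ge1$. There are holomorphically flat surfaces $M_\cN$, indexed by the subsets $\cN\subseteq\N$, whose triples are formally conjugated to \eqref{eq:typea}, such that $M_\cN$ and $M_{\cN'}$ are biholomorphic if and only if $\cN$ and $\cN'$ differ by a finite set.

Moreover, no Borel function of the Taylor coefficients, with values in a Polish space, is a complete biholomorphic invariant of the flat surfaces in this formal class.
\end{theorem}

It was known that these formal classes contain more than one analytic class, by Gong \cite{Go} for non-exceptional $\gamma$ and by \cite[\S5.1]{KS} in general. Like those authors, we distinguish germs by their periodic points. The last step of our proof is the standard zero-one law argument; compare \cite{FG,Ku}.

\begin{remark}
Theorem~\ref{thm:main} complements the theorem of \cite{KS} and does not contain it, because there $\phi^p$ has a curve of fixed points. We take the formal class as given. We do not determine which moduli occur, nor how many analytic classes a formal class of Theorem~\ref{thm:CR} contains. Non-flat surfaces violating Assumptions~\ref{ass} remain unclassified; in particular we make no claim about generic surfaces with $\gamma=\infty$.
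\end{remark}

\subsection{Organization of the paper}
\begin{itemize}
\item[-] Section~\ref{sec:model}: We construct admissible loops and estimate the flow along them.
\item[-] Section~\ref{sec:class}: We prove Theorems~\ref{thm:sect} and~\ref{thm:main}.
\item[-] Section~\ref{sec:CR}: We apply them to surfaces and prove Theorem~\ref{thm:CR}.
\item[-] Section~\ref{sec:wild}: We prove Theorem~\ref{thm:wild} by surgery.
\end{itemize}

\section{Dynamics of the model vector field}\label{sec:model}

Throughout, $\epsilon=|x|$. The letter $C$ denotes positive exponents which may change from line to line. They depend only on $\mu$ and on exponents fixed earlier, and never on $N_0$, on $N$, or on the order $m$ used later. The constants implicit in $\lesssim$ and $\asymp$ may depend on the germs. All estimates hold for $\epsilon$ small enough, uniformly over the admissible loops.

\subsection{The model}

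\begin{lemma}\label{lem:model}
Under Assumptions~\ref{ass}, in coordinates where $\tau=\sigma$, the germ $F$ belongs to a model class.
\end{lemma}

\begin{proof}
Let $\hat X$ be the formal generator of $F$. It is reversed by $\sigma$, it has the same formal first integrals as $F$, and its components generate the same ideal as those of $F-\id$ \cite[\S2.1]{KS}. So its zero is isolated.

Let $\hat H$ be the given first integral, with $\hat H(0)=0$. Its partial derivatives are coprime, hence $\hat X=\hat UX_{\hat H}$. The series $\hat U$ is a unit because the zero is isolated, and then $\hat H=O(|\xi|^3)$.

On the mirror, $\hat X=B(x)\partial_y$ with $B\not\equiv0$. The odd part of $\hat H$ is again a first integral. If it were $y^jf(x)+O(y^{j+1})$ with $f\not\equiv0$, its derivative along $\hat X$ would be $jBfy^{j-1}+O(y^j)\neq0$. So $\hat H$ is even in $y$, and so is $\hat U$. Truncate both at an order greater than $N$ and $\mu+1$.
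\end{proof}

Fix a model $X$; note that $\mu\ge4$. The Jacobian ideal of $H$ contains the $\mu$-th power of the maximal ideal. Therefore
\begin{equation}\label{eq:loj}
|\xi|^\mu\lesssim|X|\asymp|\nabla H|\lesssim|\xi|^2,\qquad |DX|\lesssim|\xi|,\qquad |H_x(x,0)|\asymp|x|^n,
\end{equation}
for some $2\le n\le\mu$. If $|z|\asymp\epsilon$, then $|\xi|\gtrsim\epsilon^{(\mu+1)/3}$ on the level curve of $H$ through $(z,0)$. On that curve,
\begin{equation}\label{eq:lower}
|X|\asymp|\nabla H|\gtrsim\epsilon^{\mu(\mu+1)/3}.
\end{equation}

\subsection{Admissible loops}

\begin{lemma}\label{lem:loop}
There is an admissible loop at every small $x\ne0$.
\end{lemma}

\begin{proof}
Let $\delta=\epsilon^\eta$, and let $\Sigma$ be the part of the level curve through $(x,0)$ lying in $\{|\xi|\le\delta\}$. We measure areas on $\Sigma$ by the flat metric $|dt|$, where $dt(X)=1$. The Euclidean area of $\Sigma$ is bounded, since $H$ is a polynomial. By \eqref{eq:lower} and \eqref{eq:loj}, the flat area $\mathfrak a$ of $\Sigma$ and the flat area $\mathfrak a'$ of the shell $\Sigma\cap\{|\xi|\ge\delta/2\}$ satisfy
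\[
\mathfrak a\lesssim\epsilon^{-2\mu(\mu+1)/3}=o(\epsilon^{-\mu^2}),\qquad \mathfrak a'\lesssim\delta^{-2\mu}=\epsilon^{-1/2}.
\]

Put $r=\epsilon^{-3/4}$. For $|t|\le10r$ the point $\xi(t)=\exp(tX)(x,0)$ stays at distance $O(\epsilon)$ from the origin. Since $|DX|=O(\epsilon)$ there, its velocity differs from $X(x,0)$ by $o(|X(x,0)|)$. So $\xi(t)$ is injective on this disc. Let $I=\xi([-r,r])$.

For $c\in[-r,r]$, follow the solution $s\mapsto\xi(c+is)$, $s>0$. Let $s(c)\le\infty$ be the first time at which it meets $I$ or the sphere $|\xi|=\delta$. The map $(c,s)\mapsto\xi(c+is)$ is injective on $\{0<s<s(c)\}$ and preserves area. This has two consequences.
\begin{itemize}
\item[-] The set of $c$ with $s(c)>\mathfrak a$ has measure at most $1$.
\item[-] A solution that reaches the sphere spends time at least $1$ in the shell. So the set of $c$ for which it reaches the sphere first has measure at most $\mathfrak a'$.
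\end{itemize}
As $1+\mathfrak a'<2r$, some solution returns to $I$: we have $\xi(c+is_0)=\xi(c')$ with $s_0\le\mathfrak a$. Injectivity on the disc gives $s_0>4r$.

Consider the polygonal line with vertices
\[
0,\qquad c+2ir,\qquad c+i(s_0-2r),\qquad t_1=c-c'+is_0 .
\]
It is a $\frac12$-Lipschitz graph over the imaginary axis. Along it the solution stays in $\{|\xi|<\delta\}$, and it ends at $(x,0)$. Extend the line by the point reflections at $0$ and at $t_1$. Since $\sigma$ reverses $X$ and fixes $(x,0)$, the solution extends by reflection as well. This gives an admissible loop with $\omega_0=2t_1$.
\end{proof}

Fix an admissible loop, and let $S_w=\Gamma+\,]-w,w[$. We write $\Theta(z,t)=\exp(tX)(z,0)$, and we also denote by $\sigma$ the map $(\zeta,t)\mapsto(\zeta,-t)$.

\begin{lemma}[Flow box]\label{lem:box}
There is an exponent $A=A(\mu)$ with the following property. For $z=x+\epsilon^A\zeta$ with $|\zeta|<3$, the solution $\Theta(z,\cdot)$ has a period $\omega_X(z)$, holomorphic in $z$, such that $\omega_X(x)=\omega_0$ and $|\omega_0/\omega_X(z)-1|\le\epsilon^{\mu^2+1}$. The map
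\[
\theta(\zeta,t)=\Theta\big(z,\ t\,\omega_X(z)/\omega_0\big)
\]
is holomorphic on $\{|\zeta|<3\}\times S_7$ and $\omega_0$-periodic in $t$. It satisfies $\theta\sigma=\sigma\theta$, $|\theta|\le2\epsilon^\eta$ and $|\det D\theta|\ge\epsilon^C$.
\end{lemma}

\begin{proof}
Let $V=\partial_z\Theta$. Along each solution, $dH(V)=H_x(z,0)$ is constant. So we can write
\[
V=cX+H_x(z,0)\,\nu,\qquad \nu=\overline{\nabla H}/|\nabla H|^2,
\]
with $c=0$ at $t=0$. Let a dot denote $d/ds$ along $\Gamma$. Both $V$ and $X$ solve the variational equation, hence
\[
\dot c\,X=H_x(z,0)\,\big(\dot t\,DX\cdot\nu-\dot\nu\big).
\]
By \eqref{eq:lower}, this gives $|V|\le\epsilon^{-C}$ for $|s|\le3\ell$, as long as the solution stays in $\{|\xi|\le\frac32\epsilon^\eta\}$. Integrating in $z$, we see by continuity in $s$ that it does stay there when $|z-x|\le\epsilon^{A_0}$, for a large exponent $A_0$. The flow for a further time of modulus at most $8$ moves points by $O(\epsilon^{2\eta})$. Thus $\Theta$ is holomorphic and bounded by $2\epsilon^\eta$ for these $z$ and for $t\in S_8$, $|\IM t|<3\ell$. Its Jacobian is
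\[
\det(V,X)=-U\,dH(V)=-UH_x(z,0),
\]
of modulus $\asymp\epsilon^n$.

The point $\Theta(z,\omega_0)$ is within $\epsilon^{-C}|z-x|$ of $(x,0)$. By Cauchy's estimates and the inverse function theorem, for $A$ large it equals $\Theta(z',t')$ with $|z'-x|,|t'|\le\epsilon^{-C}|z-x|$. Since $H(z',0)=H(z,0)$, we have $z'=z$. So $\omega_X(z)=\omega_0-t'$ is a period, and the bound on it holds for $A$ large. The map $\theta$ is then defined for $t\in S_7$ with $|\IM t|<2\ell$, and it extends by periodicity.
\end{proof}

For $z$ close to $x$, the curve $(\omega_X(z)/\omega_0)\Gamma$ is an admissible loop at $z$. Together with Lemma~\ref{lem:loop}, this shows that every model has an atlas.

Cauchy's estimates and the inverse function theorem also give a \emph{lifting property} on $\{|\zeta|\le\frac52\}\times S_{13/2}$. There $\theta$ is injective on balls of radius $\epsilon^{C}$. For large $L$, every point within $\epsilon^L$ of $\theta(q)$ equals $\theta(q')$ for a unique $q'$ within $\epsilon^{L-C}$ of $q$.

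\subsection{Variation of the period}

Let $\Delta_x=\{|z-x|<\epsilon^A\}$, and let $c\Delta_x$ be the concentric disc of $c$ times the radius.

\begin{lemma}\label{lem:twist}
There is a point $z_*\in\frac14\Delta_x$ with $|\omega_X'(z_*)|\ge\epsilon^C$.
\end{lemma}

\begin{proof}
For a cycle $\delta$ in the Milnor fibre $\{H=E\}$, let $I_\delta(E)=\int_\delta dt$. This is a period of the Gelfand--Leray form $\pm\,dx\wedge dy/(U\,dH)$. The loop defines a cycle, again denoted by $\Gamma$, and $\omega_X(z)=I_\Gamma(H(z,0))$. Put $E_0=H(x,0)$. We use three classical facts.
\begin{enumerate}
\item Each $I_\delta$ is a convergent series in terms $E^\alpha(\log E)^k$, with $\alpha>-1$ rational and $k$ bounded \cite{Ma,AGV}.
\item For an isolated plane curve singularity, the monodromy $\mathsf M$ has no non-trivial Jordan block for the eigenvalue $1$ \cite{St}.
\item The $\mathsf M$-invariant cohomology of the fibre is spanned by the forms $df_k/f_k$, where the $f_k$ are the irreducible factors of $H$. This follows from the Wang sequence of the Milnor fibration.
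\end{enumerate}

Let $\mathsf P$ be the spectral projector of $\mathsf M$ for the eigenvalue $1$. By (2), the cycle $\mathsf P\Gamma$ is invariant. By (1), the period over an invariant cycle is holomorphic at $E=0$. By (2) and (3), the numbers $\int_\Gamma df_k/f_k$ determine $\mathsf P\Gamma$ linearly. The quotient $X.f_k/f_k$ is holomorphic, and it vanishes at the origin because $X$ has no linear part. Hence
\[
|I_{\mathsf P\Gamma}(E_0)|\lesssim\max_k\Big|\int_\Gamma \frac{X.f_k}{f_k}\,dt\Big|\lesssim\epsilon^\eta\ell .
\]
As $|I_\Gamma(E_0)|=|\omega_0|\ge\ell$, it follows that $|I_{(1-\mathsf P)\Gamma}(E_0)|\ge\frac12$.

Now $1-\mathsf P$ is the product of $\mathsf M-1$ and a fixed polynomial in $\mathsf M$. So $I_{(1-\mathsf P)\Gamma}(E_0)$ is a fixed linear combination of increments of $I_\Gamma$ over turns around the circle $|E|=|E_0|$. Therefore $w=E\,I_\Gamma'(E)$ satisfies $|w|\gtrsim1$ at some point reached from $E_0$ after a bounded number of turns.

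The functions $EI_\delta'$ span a monodromy-invariant space of dimension $J\le\mu$, and they have moderate growth. By Fuchs' theorem they solve a monic equation of order $J$ in $E\frac d{dE}$ whose coefficients are holomorphic at $0$. Gronwall's inequality along the circle gives
\[
\sum_{j<J}\big|(E\tfrac d{dE})^jw(E_0)\big|\gtrsim1 .
\]
By Cauchy's estimates, $|w|\gtrsim\epsilon^{A\mu}$ somewhere in the disc $|E/E_0-1|<\epsilon^A$. This disc lies in the image of $\frac14\Delta_x$ under $z\mapsto H(z,0)$, and $|\omega_X'(z)|\asymp|w|/\epsilon$.
\end{proof}

\section{Analytic classification}\label{sec:class}

\subsection{Construction of the invariant annuli}

Let $\mathcal B_w$ be the Banach space of bounded holomorphic $\omega_0$-periodic functions on $S_w$, where $w\in\{2,3\}$. For $g\in\mathcal B_w$ let $[g]=\omega_0^{-1}\int_0^{\omega_0}g\,dt$. Put $c_0=\frac1{100}$. In the next two lemmas $c_1$ and $C_1$ denote absolute constants.

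\begin{lemma}\label{lem:diff}
Let $|\beta-1|<c_0$ and $g\in\mathcal B_w$. There are a unique $k\in\mathcal B_w$ with $k(0)=0$ and a unique constant $c$ such that
\begin{equation}\label{eq:diff}
k(t+\beta)-k(t)=g(t)-c\qquad\text{whenever } t,\,t+\beta\in S_w .
\end{equation}
One has $c=[g]$. The operator $\mathcal L_\beta:g\mapsto k$ is holomorphic in $\beta$, and $\|\mathcal L_\beta\|\le C_1\ell$.
\end{lemma}

\begin{proof}
If $g=0$, then $k'$ extends to an entire function with the periods $\beta$ and $\omega_0$. These are independent over $\R$, so $k'$ is constant. Hence $k=0$ and $c=0$, which proves uniqueness.

Let $g_1$ be the primitive of $g-[g]$ vanishing at $0$. It is periodic, and $\|g_1\|\le C_1\ell\|g\|$. For $t\in S_w+\frac12$ define
\[
k_0(t)=\frac{\pi}{2i\beta^2}\int\frac{g_1(v)\,dv}{\sin^2\big(\pi(v-t)/\beta\big)},
\]
where we integrate upwards along the horizontal translate of $\Gamma$ through $t-\frac12$. By the Lipschitz bound, this contour stays at a fixed distance from the poles $t+\beta\mathbb Z$, and the kernel decays exponentially along it. So $k_0$ is holomorphic, periodic, and bounded by an absolute multiple of $\|g_1\|$.

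The contours for $t$ and for $t+\beta$ enclose only the pole $v=t$. The residue theorem gives $k_0(t+\beta)-k_0(t)=g_1'(t)=g(t)-[g]$. We extend $k_0$ to the rest of $S_w$ by the formula $k_0(t)=k_0(t+\beta)-g(t)+[g]$, and we put $k=k_0-k_0(0)$. Both formulas for $k_0$ are bounded and holomorphic in $\beta$.
\end{proof}

\begin{lemma}\label{lem:curve}
Let $\cF(\zeta,t)=(\zeta,t+1)+f(\zeta,t)$ be holomorphic on $\{|\zeta|<2\}\times S_5$. Assume that $f$ is $\omega_0$-periodic in $t$, that $\|f\|\le c_1/\ell$, and that $\cF\sigma\cF=\sigma$ where defined. Then for each $|\zeta_0|<1$ there is a unique pair $(k,\beta)\in\mathcal B_w^2\times\C$, with $k(0)=0$ and $\|k\|,|\beta-1|\le c_0/2$, such that $K(t)=(\zeta_0,t)+k(t)$ satisfies
\[
K(t+\beta)=\cF(K(t))\qquad\text{whenever }t,\,t+\beta\in S_w .
\]
Moreover $K(-t)=\sigma K(t)$. The pair is holomorphic in $\zeta_0$, equals $(0,1)$ for $f=0$, and is $C_1\ell$-Lipschitz in $f$.
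\end{lemma}

\begin{proof}
We add an unknown $\kappa\in\C$. Let $V_\kappa(\zeta,t)=(\zeta+\frac\kappa2,t)$ and $\cF_\kappa=V_\kappa\cF V_\kappa$. The equation $K(t+\beta)=\cF_\kappa(K(t))$ reads
\[
k(t+\beta)-k(t)=(\kappa,1-\beta)+g(t),\qquad g=f\circ V_\kappa\circ K .
\]
By Lemma~\ref{lem:diff} it is equivalent to the fixed point problem
\[
k=\mathcal L_\beta g,\qquad (-\kappa,\beta-1)=[g]
\]
for the triple $(k,\kappa,\beta-1)$. The right side is holomorphic on the ball of radius $c_0$, and is bounded there by an absolute multiple of $\ell\|f\|$. For $c_1$ small, Cauchy's estimates make it a contraction of the ball of radius $c_0/2$. This gives a unique solution, with the stated dependence on $\zeta_0$ and $f$.

Since $V_\kappa$ commutes with $\sigma$, we have $\cF_{-\kappa}\sigma\cF_\kappa=\sigma$. Put $K^*(t)=\sigma K(-t)$. Then
\[
\cF_{-\kappa}(K^*(t))=\cF_{-\kappa}\sigma\cF_\kappa(K(-t-\beta))=\sigma K(-t-\beta)=K^*(t+\beta).
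\]
So $(K^*,-\kappa,\beta)$ is a solution with the same value at $t=0$. By uniqueness, $\kappa=0$ and $K^*=K$.
\end{proof}

Let $F$ be in the model class. In the chart $\theta$, the map $\exp X$ is $(\zeta,t)\mapsto(\zeta,t+\omega_0/\omega_X(z))$. On the image of $\theta$ we have $F-\exp X=O(\epsilon^{\eta N})$. For $N$ large, $F$ therefore lifts to a map
\[
\cF(\zeta,t)=\big(\zeta,\ t+\omega_0/\omega_X(z)\big)+O(\epsilon^{\eta N-C}),\qquad \theta\cF=F\theta .
\]
Periodicity and the identity $\cF\sigma\cF=\sigma$ follow from the uniqueness of lifts. Also $\|f\|\le2\epsilon^{\mu^2+1}\le c_1/\ell$. We apply Lemma~\ref{lem:curve} with $w=3$ and define, for $z=x+\epsilon^A\zeta_0\in\Delta_x$,
\[
\omega(z)=\omega_0/\beta,\qquad \Psi(z,T)=\theta(K(\beta T)).
\]
These are holomorphic and satisfy \eqref{eq:Psi}. The strip $\beta^{-1}S_3$ contains the unit disc.

\begin{proposition}\label{prop:annuli}
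Let $F,\tilde F$ be in the model class.
\begin{enumerate}
\item For $F=\exp X$ one has $\omega=\omega_X$ and $\Psi=\Theta$. If $\tilde F-F=O(|\xi|^m)$ with $m\ge N$, then $|\tilde\omega-\omega|$ and $|\tilde\Psi-\Psi|$ are at most $\epsilon^{\eta m-C}$ on $\Delta_x\times\{|T|<1\}$.
\item Let $G=\id+O(|\xi|^N)$ be analytic, with $G\sigma=\sigma G$ and $GF=\tilde FG$. Write $G(z,0)=(g(z),0)$. Then on $\frac12\Delta_x$,
\[
\tilde\omega\circ g=\omega,\qquad \tilde\Psi\circ(g\times\id)=G\circ\Psi .
\]
\item The germs of $\omega$ and $\Psi$ at a point $z\in\Delta_x$ do not change when $(x,\Gamma)$ is replaced by a sufficiently close admissible loop.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For $\exp X$ the solution is $k=0$, $\beta=\omega_0/\omega_X(z)$. The lifts of $F$ and $\tilde F$ differ by at most $\epsilon^{\eta m-C}$, and the solution is Lipschitz in $f$.

(2) The map $G$ lifts to $\mathcal G=\id+O(\epsilon^{\eta N-C})$, which conjugates $\cF$ to $\tilde\cF$. So $(\mathcal G\circ K,\beta)$ is the solution for $\tilde\cF$ through the point corresponding to $g(z)$.

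(3) Take the curve through $(z,0)$ constructed from the nearby loop, and reparametrize it linearly to have period $\omega_0$. It is defined on $S_2$. It is within $\epsilon^{\eta N-C}$ of the closed trajectory $\theta(\zeta_0,\cdot)$ of $X$, by the proof of (1). So it lifts to a solution as in Lemma~\ref{lem:curve} with $w=2$, and uniqueness applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sect}]
By (3), the germs constructed at the points of $D_i$ fit together into $\omega_i$ and $\Psi_i$. By (1) and the lifting property,
\begin{equation}\label{eq:near}
\Theta^{-1}\circ\Psi_i=\id+O(\epsilon^{\eta N-C})\qquad\text{on }\ \Delta_x\times\{|T|<0.9\}.
\end{equation}
For $N$ large, Cauchy's estimates show that this map is invertible on $\frac34\Delta_x\times\{|T|<0.8\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We choose $N_0$ larger than the finitely many exponents $C$ and $A$ that occur, and than their sums used below. We then choose $N$ so that $\eta N-C>N_0$ for each of these exponents.

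The implication (1)$\Rightarrow$(2) is trivial, and (2)$\Rightarrow$(3) follows from Proposition~\ref{prop:annuli}(2). Assume now that \eqref{eq:agree} holds.

\medskip\noindent\emph{Step 1: gluing.}
Put $G_i=\tilde\Psi_i\circ(g\times\id)\circ\Psi_i^{-1}$. By \eqref{eq:near}, the map $G_i\circ\Theta$ is holomorphic and bounded for small $z\in D_i$ and $|T|<\frac12$. By \eqref{eq:agree}, $G_i\circ\Theta=G_j\circ\Theta$ near $T=0$, hence for all $|T|<\frac12$. We obtain one bounded holomorphic map $\mathbf G(z,T)$ on $\{0<|z|<\delta\}\times\{|T|<\frac12\}$. It extends holomorphically across $z=0$.

\medskip\noindent\emph{Step 2: the Taylor series of $g$.}
For $m\ge N$, let $\hat G_m$ be the Taylor polynomial of $\hat G$ of degree $m$, and let $g_m$ be its restriction to the mirror. The germ $F_m=\hat G_m^{-1}\tilde F\hat G_m$ is in the model class, and $F_m-F=O(|\xi|^m)$. Apply Proposition~\ref{prop:annuli}(2) to $F_m,\tilde F$, and Proposition~\ref{prop:annuli}(1) to $F_m,F$. On $\frac12\Delta_x$, for $x\in D_i$, we get
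\begin{equation}\label{eq:approx}
\tilde\omega_i\circ g_m=\omega_i+O(\epsilon^{\eta m-C}),\qquad
\tilde\Psi_i\circ(g_m\times\id)=\hat G_m\circ\Psi_i+O(\epsilon^{\eta m-C}).
\end{equation}
Since $\tilde\omega_i\circ g=\omega_i$, it follows that $\tilde\omega_i\circ g-\tilde\omega_i\circ g_m=O(\epsilon^{\eta m-C})$.

Let $z_*$ be the point of Lemma~\ref{lem:twist}. As $\tilde\omega_i-\omega_X=O(\epsilon^{\eta N-C})$, we have $|\tilde\omega_i'(z_*)|\ge\epsilon^C$. Also $|\tilde\omega_i''|\le\epsilon^{-C}$ on $\frac12\Delta_x$, and both $g(z_*)$ and $g_m(z_*)$ are within $O(\epsilon^{N_0})$ of $z_*$. Hence
\[
|g(z_*)-g_m(z_*)|\le\epsilon^{\eta m-C}.
\]
This holds along a sequence $z_*\to0$, and $g-g_m$ is holomorphic at $0$. So $g-g_m=O(|z|^{\eta m-C})$.

\medskip\noindent\emph{Step 3: convergence.}
By Step 2 and \eqref{eq:approx}, $\mathbf G-\hat G_m\circ\Theta=O(|z|^{\eta m-C})$ for every $m$. So the formal series $\hat G\circ\Theta$ is the Taylor series of $\mathbf G$, and it converges.

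By \eqref{eq:loj}, for bounded $T$ we have $\Theta(z,T)=(z,cz^nT)+O(z^{n+1})$ with $c\neq0$. Thus $\Theta$ is the composition of a local biholomorphism of $(\C^2,0)$ with $\pi(x,s)=(x,x^ns)$. Therefore $\hat G\circ\pi$ converges. The substitution $\pi$ sends distinct monomials to distinct monomials, and multiplies degrees by at most $n+1$. So $\hat G$ converges.

\medskip
Finally, take $\tilde F=F$ and $g=\id$. Then $\mathbf G=\Theta$, and Step 3 gives $\hat G=\id$. This proves the uniqueness of the formal conjugacy. \qed

\section{Non-flat surfaces}\label{sec:CR}

\subsection{The formal first integral}

Linearize the semisimple part of $\phi$ by a formal map commuting with $\sigma$, as in \cite[\S2.2]{KS}; this step uses no first integral. Then $\hat X$ is preserved by $\Lambda$ and reversed by $\sigma$. The invariants of the dihedral group $\langle\sigma,\Lambda\rangle$ are the series in $h,u$. Its anti-invariants are their multiples by $v=\xi_1^p-\xi_2^p$, and $v^2=u^2-4h^p$. So $\hat X.h=vP$ and $\hat X.u=pvQ$ for some series $P,Q$ in $(h,u)$, which is \eqref{eq:PD}.

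\begin{proof}[Proof of Theorem~\ref{thm:CR}, parts 1 and 2]
On invariant functions, $\hat X$ acts as $vY$, where $Y=P\partial_h+pQ\partial_u$. Let $a\ne0$. Then $Y$ is non-singular, so it has a formal first integral
\[
\hat H=u+b_2h^2+O(hu,h^3),\qquad b_2=-\frac{pb}{2a}.
\]
A direct computation shows that $\hat X$ is a unit times $X_{\hat H}$. So Assumptions~\ref{ass} hold as soon as the fixed point is isolated.

Since $\hat X.h=vP$, a formal curve of zeros of $\hat X$ must be one of the lines $\xi_1=\lambda^j\xi_2$, and $\hat H$ must vanish on it. On such a line,
\[
\hat H=2\xi_2^p+b_2\lambda^{2j}\xi_2^4+\dots,
\]
where the omitted terms have either even degree at least $6$ or degree greater than $p$. This series is non-zero if $p$ is odd. Its order is $\min(p,4)$ for all $j$ exactly when $M$ is generic. This proves part 2, by Theorem~\ref{thm:main} and Remark~\ref{rem:general}. It also shows that genericity does not depend on the coordinates.

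A flat surface has a Morse first integral \cite[\S4.1]{KS}. After averaging, we may write it as a series $L(h,u)$ with $L_h(0)\neq0$. Then $0=Y.L(0)=aL_h(0)$, so $a=0$.

For a fixed normalization procedure, $a$ and $b$ are polynomials in finitely many Taylor coefficients of $M$ and their conjugates. So for density it suffices to find one generic surface. Let $H=\xi_1^p+\lambda^{p/2}\xi_2^p+h^2$, which has real coefficients, and let $X=i(H_{\xi_2}\partial_{\xi_1}-H_{\xi_1}\partial_{\xi_2})$. This field is reversed by $\Lambda^{1/2}\sigma$ and by $\rho(\xi)=\bar\xi$. Put
\[
\tau_1=\exp\big(\tfrac1{2p}X\big)\Lambda^{1/2}\sigma,\qquad \tau_2=\rho\tau_1\rho .
\]
This is a Moser--Webster triple with $\phi=\Lambda\exp(\frac1pX)$. It has $a\neq0$ and $|b_2|=1$, so the corresponding surface is generic.
\end{proof}

\subsection{A finite atlas}

Let $M$ be generic. By truncating the formal coordinate change, we obtain a model $X=UX_H$ in which $U$ and $H=u+b_2h^2+O(hu,h^3)$ are polynomials in $h,u$. Restricting \eqref{eq:loj} to $\xi_2=0$ shows that $\mu\ge p-1$.

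\begin{lemma}\label{lem:finite}
This model has an atlas of finitely many sectors. On each of them $\omega_X(x)$ is asymptotic to a non-zero constant times $x^{-k}$ or $x^{-k}\log x$, for some $k>0$.
\end{lemma}

\begin{proof}
\emph{The cases $p=3,4$.} The lowest homogeneous part $X_0$ of $X$ is itself a model. Given a direction, Lemma~\ref{lem:loop} provides an admissible loop $\Gamma$ for $X_0$, of period $\omega_0$, at some point $x_0$ in this direction. We have $r^{1-p}X(r\xi)\to X_0(\xi)$ as $r\to0$. Let $x=rx_1$ with $x_1$ near $x_0$ and $r$ small. Along $r^{2-p}\Gamma$, the solution of $X$ through $(x,0)$ stays of size $O(|x|)$. It returns close to its starting point, on the same level curve. So it closes up at a time $\omega_X(x)\sim\omega_0(x_0/x)^{p-2}$. The curves $(\omega_X(x)/\omega_0)\Gamma$ are admissible on a sector around the given direction. Finitely many such sectors cover all directions.

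\emph{The case $p\ge5$.} Consider the level curve through $\xi_1=\xi_2=x$, and put $h=x^2w$. For $|w|\le4$ the curve projects to a graph $u=b_2x^4(1-w^2+O(x))$. So $v^2=u^2-4h^p$ has four zeros there, namely the solutions of
\[
1-w^2+O(x)=\pm2b_2^{-1}x^{p-4}w^{p/2}.
\]
We label them so that $w_1=1$, $w_2\to1$ and $w_3,w_4\to-1$. Both $w_1-w_2$ and $w_3-w_4$ are asymptotic to non-zero multiples of $x^{p-4}$. Since $X.h$ is a unit times $v$, we have, uniformly on $|w|\le3$,
\begin{equation}\label{eq:ell}
dt=\frac{c\,(1+o(1))}{x^2}\,\varpi,\qquad \varpi=\frac{dw}{\sqrt{\prod_k(w-w_k)}},\qquad c\neq0 .
\end{equation}
We use two paths starting at $w_1$.

The first is the segment $[w_1,w_2]$. Along it, the argument of $\pm\varpi$ is $\frac\pi2+o(1)$, and $\int\varpi\to\pm\frac{i\pi}2$.

The second ends at $w_3$, and is defined for $\arg x$ in a bounded interval. Near $w=1$ write $w=\frac12(w_1+w_2)+\frac12(w_1-w_2)\cosh s$, so that $\varpi=ds/(w+1+o(1))$. Choose a value $s_*=(p-4)\log\frac1x+O(1)$ at which $w=0.99$. Follow the straight segment from $s=0$ to $s_*$; its argument is $o(1)$, and $|w-1|\le0.02$ on it. Then follow the real segment from $0.99$ to $-0.99$. Then reach $w_3$ by the same construction near $w=-1$. Along the whole path the argument of $\varpi$ stays within $0.1$ of $0$, and $\int\varpi\sim(p-4)\log\frac1x$.

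Cover the directions of $x$ by the eight sectors on which $\arg(cx^{-2})$ is within $\frac\pi4+0.1$ of a multiple of $\frac\pi2$. On each sector, for one of the two paths, $\pm dt$ stays within $\frac\pi4+0.2<\arctan2$ of the upward direction. Both signs are available, because the path starts at a branch point. So the path corresponds to a graph of Lipschitz constant $<2$ in the time plane, going from $0$ to some $t_1$.

At time $t_1$ we have $v=0$. So the solution is then fixed by a reflection $\Lambda^j\sigma$, which reverses $X$. Extend the graph by the point reflections at $0$ and $t_1$. The solution then satisfies $\xi(t+2t_1)=\Lambda^j\xi(t)$, and has period $2pt_1$. Along it $|\xi|^p\lesssim|u|+|v|\lesssim\epsilon^4$, so $|\xi|<\epsilon^\eta$. The loop is therefore admissible. It depends continuously on $x$, and \eqref{eq:ell} gives the asymptotics of the period.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CR}, part 3]
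Shrink the sectors slightly, and subdivide them if necessary. By Lemma~\ref{lem:finite}, Proposition~\ref{prop:annuli}(1) and Cauchy's estimates, $z\omega_i'/\omega_i\to-k$. So $\omega_i$ is injective on $D_i$ near $0$, and
\[
g_i=\tilde\omega_i^{-1}\circ\omega_i=z+O(|z|^{N_0})
\]
is well defined.

The equations \eqref{eq:agree} imply $\tilde\varphi_{ij}=\varphi_{ij}$. Conversely, assume $\tilde\varphi_{ij}=\varphi_{ij}$. On $T=0$ this says $\tilde\omega_i\circ\tilde\omega_j^{-1}=\omega_i\circ\omega_j^{-1}$, that is, $g_i=g_j$. The $g_i$ thus glue to a holomorphic germ $g$, and this germ satisfies \eqref{eq:agree}.
\end{proof}

\section{The formal type (a)}\label{sec:wild}

In this section we prove Theorem~\ref{thm:wild}. We use the coordinates $(\xi_1,\xi_2)$ on a fixed small polydisc; all maps are defined on a larger one, so that the compositions below make sense. A diffeomorphism $\cA$ reversed by both $\sigma$ and $\rho(\xi)=\bar\xi$ defines a triple $(\cA\sigma,\sigma\cA,\rho)$, with $\phi=\cA^2$. The normal form \eqref{eq:typea} corresponds to $\cA_*=R(\alpha(h))$.

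\subsection{Local modifications}

Choose real numbers $h_j\searrow0$ such that $R_j=R(\alpha(h_j))$ has odd prime order $q_j$, with the $q_j$ distinct. Choose $r_j>0$ so that the discs $|h-h_j|<5r_j$ are disjoint and avoid $0$, and so that $\alpha$ is injective on each. Put $a_j=\alpha-\alpha(h_j)$ and $u_j=\xi_1^{q_j}+\xi_2^{q_j}$. For a small $e_j>0$ let
\[
Z_j=i\big(a_j(h)+e_ju_j\big)\bE,\qquad \cA_j=R_j\exp Z_j .
\]
The field $Z_j$ commutes with $R_j$, and is reversed by $\sigma$ and $\rho$. So $\cA_j$ is reversed by $\sigma$ and $\rho$. For $e_j=0$ it equals $\cA_*$.

On the region $r_j<|h-h_j|<4r_j$, the maps $\cA_j$ and $\cA_*$ are holomorphically conjugated. Indeed, for small $e_j$, Laurent expansion on the level curves of $h$ gives
\[
\frac1{a_j+e_ju_j}=\frac1{b_j(h)}+\bE.w,\qquad b_j=a_j\big(1-4e_j^2h^{q_j}a_j^{-2}\big)^{1/2}.
\]
Here $w$ is holomorphic, $R_j$-invariant and odd under $\sigma$, and $w(\bar\xi)=\overline{w(\xi)}$. The map $\xi\mapsto(e^{b_jw}\xi_1,e^{-b_jw}\xi_2)$ sends $Z_j$ to $ib_j\bE$. The scaling $\xi\mapsto(\tilde h/h)^{1/2}\xi$, where $a_j(\tilde h)=b_j(h)$, sends $ib_j\bE$ to $ia_j\bE$. The inverse of the composed map has the form
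\[
\xi\mapsto e^{v_j(h)}\big(e^{w_j(\xi)}\xi_1,\ e^{-w_j(\xi)}\xi_2\big).
\]
It commutes with $R_j$, $\sigma$ and $\rho$, and it conjugates $\cA_*$ to $\cA_j$. The functions $v_j,w_j$ tend to $0$ with $e_j$.

Multiply $v_j$ and $w_j$ by a smooth real function of $|h-h_j|$ that equals $0$ on $[0,2r_j]$ and $1$ on $[3r_j,4r_j]$. We obtain a smooth diffeomorphism $\Phi_j$, defined on $W_j=\{|h-h_j|<4r_j\}$, which commutes with $\sigma$ and $\rho$. It satisfies $h\circ\Phi_j=\varphi_j\circ h$ for a smooth diffeomorphism $\varphi_j$ of one variable.

\subsection{Surgery}

Let $J_*$ be the standard complex structure. Given $\cN\subseteq\N$, define
\[
(J_\cN,\cA_\cN)=
\begin{cases}
(\Phi_j^*J_*,\ \Phi_j^{-1}\cA_j\Phi_j)&\text{on }W_j,\ j\in\cN,\\
(J_*,\ \cA_*)&\text{elsewhere}.
\end{cases}
\]
The two definitions agree near the boundary of $W_j$. Choose $e_j$ so small that the modification on $W_j$ has $C^j$-norm less than $2^{-j}$. Then $J_\cN$ and $\cA_\cN$ are smooth, and agree with $J_*$ and $\cA_*$ to infinite order along $h=0$. They depend continuously on $\cN\in\{0,1\}^\N$ in the $C^\infty$ topology.

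Off $h=0$, the structure $J_\cN$ is integrable, $\cA_\cN$ and $\sigma$ are holomorphic for it, and $\rho$ is antiholomorphic. By continuity the same holds everywhere. The Newlander--Nirenberg theorem \cite{NN} gives a holomorphic chart at the origin. In it, $(\cA_\cN\sigma,\sigma\cA_\cN,\rho)$ is a Moser--Webster triple $\mathcal T_\cN$. The Taylor series of the chart contains no $\bar\xi$, because $J_\cN-J_*$ vanishes to infinite order at $0$. So this series conjugates $\mathcal T_\cN$ formally to \eqref{eq:typea}.

The function $h$ is invariant under $\cA_\cN$ and $\sigma$. It is holomorphic for $J_\cN$ if the $h$-disc is given the smooth complex structure pulled back by the maps $\varphi_j$, $j\in\cN$. Composing $h$ with an isothermal coordinate yields a holomorphic Morse first integral. So the surface $M_\cN$ corresponding to $\mathcal T_\cN$ is holomorphically flat \cite[\S4.1]{KS}.

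\subsection{Proof of Theorem~\ref{thm:wild}}

If $\cN$ and $\cN'$ differ by a finite set, the two structures coincide near the origin. So $M_\cN$ and $M_{\cN'}$ are biholomorphic.

For the converse, call a periodic orbit of $\phi_\cN=\cA_\cN^2$ \emph{non-degenerate} if its return map has a multiplier different from $1$. We claim that $\phi_\cN$ has a non-degenerate orbit of period $q_j$ if and only if $j\in\cN$.

Let $j\in\cN$. The points with $h=h_j$ and $u_j=0$ are zeros of $Z_j$. They have period $q_j$, and $|\xi_1|=|\xi_2|=\sqrt{h_j}$. There $DZ_j$ has the eigenvalue $2ie_jq_j\xi_1^{q_j}$, which is small and non-zero. So these orbits are non-degenerate, and they tend to the origin as $j\to\infty$.

Let $j\notin\cN$, and consider an orbit of period $q_j$. If it lies outside the modified regions, the differential of the return map preserves $\bE$ and $dh$. Both are non-zero and $dh(\bE)=0$, so both multipliers equal $1$. If it lies in $W_k$ with $k\in\cN$, transport it by $\Phi_k$. Its image contains no zero of $Z_k$, since such zeros have period $q_k\ne q_j$. The same argument then applies with $Z_k$ in place of $\bE$. This proves the claim.

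If $\cN\smallsetminus\cN'$ is infinite, a conjugacy of germs would carry the non-degenerate orbits of period $q_j$, for large $j\in\cN\smallsetminus\cN'$, to non-degenerate orbits of $\phi_{\cN'}$. This contradicts the claim, and the first assertion follows.

Suppose now that $\mathcal I$ is a complete Borel invariant. Consider the set of pairs $(\cN,M)$ such that the triple of $M$ is isomorphic to $\mathcal T_\cN$. It is an analytic set, in the sense of descriptive set theory. Indeed, it is defined by the existence of a smooth chart, on a ball of radius $1/k$ for some $k$, satisfying Borel conditions. So the function $\cN\mapsto\mathcal I(M_\cN)$ has an analytic graph, and is therefore Borel \cite[Theorem~14.12]{Ke}.

This function is unchanged by finite modifications of $\cN$. By Kolmogorov's zero-one law it is constant almost everywhere for the coin-tossing measure. But its level sets are countable by the first assertion, which is a contradiction. \qed

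\begin{thebibliography}{99}

\bibitem{Ab} M.~Abate, \emph{Discrete holomorphic local dynamical systems}, in: Holomorphic dynamical systems, Lecture Notes in Math.\ 1998, Springer, 2010.

\bibitem{AGV} V.~I.~Arnold, S.~M.~Gusein-Zade, A.~N.~Varchenko, \emph{Singularities of differentiable maps, Vol.~II}, Birkh\"auser, 1988.

\bibitem{Bi} G.~D.~Birkhoff, \emph{D\'eformations analytiques et fonctions auto-\'equivalentes}, Ann.\ Inst.\ H.~Poincar\'e 9 (1939).

\bibitem{BG} X.~Buff, N.~Goncharuk, \emph{Complex rotation numbers}, arXiv:1308.3510.

\bibitem{CMS} C.~Carminati, S.~Marmi, D.~Sauzin, \emph{There is only one KAM curve}, arXiv:1104.2979.

\bibitem{CS} M.~Chatal, L.~Stolovitch, \emph{Sectorial normalization of one resonant biholomorphisms near a fixed point}, arXiv:2609.24695.

\bibitem{Ec} J.~\'Ecalle, \emph{Les fonctions r\'esurgentes, I--III}, Publ.\ Math.\ d'Orsay, 1981--1985.

\bibitem{FG} M.~Foreman, A.~Gorodetski, \emph{Anti-classification results for smooth dynamical systems}, arXiv:2206.09322.

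\bibitem{Go} X.~Gong, \emph{Fixed points of elliptic reversible transformations with integrals}, Ergodic Theory Dynam.\ Systems 16 (1996); arXiv:math/9506201.

\bibitem{GS} X.~Gong, L.~Stolovitch, \emph{A survey on normal forms of real submanifolds with CR singularity}, arXiv:2605.13157.

\bibitem{Ke} A.~S.~Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem{KS} M.~Klime\v s, L.~Stolovitch, \emph{Reversible parabolic diffeomorphisms of $(\C^2,0)$ and exceptional hyperbolic CR-singularities}, arXiv:2204.09449.

\bibitem{Ku} P.~Kunde, \emph{There is no complete numerical invariant for smooth conjugacy of circle diffeomorphisms}, arXiv:2209.02137.

\bibitem{Ma} B.~Malgrange, \emph{Int\'egrales asymptotiques et monodromie}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ 7 (1974), 405--430.

\bibitem{MW} J.~Moser, S.~Webster, \emph{Normal forms for real surfaces in $\C^2$ near complex tangents and hyperbolic surface transformations}, Acta Math.\ 150 (1983), 255--296.

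\bibitem{NN} A.~Newlander, L.~Nirenberg, \emph{Complex analytic coordinates in almost complex manifolds}, Ann.\ of Math.\ 65 (1957), 391--404.

\bibitem{No} N.~E.~N\"orlund, \emph{Vorlesungen \"uber Differenzenrechnung}, Springer, 1924.

\bibitem{Ru} H.~R\"ussmann, \emph{Kleine Nenner I: \"Uber invariante Kurven differenzierbarer Abbildungen eines Kreisringes}, Nachr.\ Akad.\ Wiss.\ G\"ottingen (1970).

\bibitem{St} J.~H.~M.~Steenbrink, \emph{Mixed Hodge structure on the vanishing cohomology}, in: Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977, 525--563.

\bibitem{Vo} S.~M.~Voronin, \emph{Analytic classification of germs of conformal mappings $(\C,0)\to(\C,0)$ with identity linear part}, Funct.\ Anal.\ Appl.\ 15 (1981), 1--13.

\end{thebibliography}

\end{document}
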